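# Double field theory exists to all orders in α′

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a dimension-independent higher-derivative deformation of the NS–NS action has a local, background independent, manifestly $O(D,D)$-invariant formulation if and only if it is T-duality invariant on a circle. An equivalent condition is that its tree amplitudes never contract a left with a right polarization. The theorem applies to the tree-level bosonic, heterotic and type II actions at every order in $\alpha'$. This includes the $\zeta(3)\alpha'^3$ correction, for which such a formulation was believed impossible.

## 1. The problem and previous results

Vaisman [1] interprets the field of double field theory as a compatible metric on a para-Hermitian manifold and builds an action from it. He leaves open whether that action is physical. The underlying question is whether the actual action of string theory can be written in this geometry, with T-duality manifest before compactification. We answer it on the flat para-Kähler model $\mathbb R^{2D}$, with fields constant along one Lagrangian foliation (the strong constraint).

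The previous results are as follows.

* At two derivatives the answer is yes [2,3,4]. The generalized curvature does not contain the full Riemann tensor [5], so higher corrections cannot be built in the usual way.
* At order $\alpha'$ there is a formulation with generalized frames [6]. For the bosonic and heterotic strings there is none with the generalized metric alone [7].
* The frame formulation extends to order $\alpha'^2$ [8]. Its most recent development [9] still misses the $\zeta$-valued corrections, which start at order $\alpha'^3$ in all these string theories.
* At order $\alpha'^3$, Hronek and Wulff [10] found an obstruction when generalized diffeomorphisms are undeformed. Hsia, Kamal and Wulff [11] argued that no local choice of fields makes T-duality manifest.
* String field theory gives duality-covariant expansions about a fixed background [3,12], and $O(d,d)$ symmetry after compactification [13]. As [7] shows, such an expansion need not resum to a background independent action in the same fields.

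We prove existence at all orders, allowing the gauge transformations to be deformed. The relation to [10,11] is discussed in Section 8.

## 2. The theorem

### Fields

Let $V$ be $D$-dimensional Minkowski space, $\bar V$ a second copy, and $K=O(V)\times O(\bar V)\subset G=O(D,D)$. Put $e^{-2d}=e^{-2\phi}\sqrt{|g|}$.

In the *metric version* the fields are $d$ and the generalized metric $\mathcal H\in G/K$, which encodes $(g,B)$. In the *frame version* they are $d$ and $E\in G$, which encodes $B$ and two vielbeins $e^\pm$ of $g$.

Near the flat background write $E=E_0\exp\theta$ and $\psi=(\theta,d)\in\Psi$. In the metric version $\theta=e\in V\otimes\bar V$. In the frame version $\theta$ also has Lorentz components in $\Lambda^2V\oplus\Lambda^2\bar V$. We identify $V$ with $\bar V$ so that both halves of the doubled derivative equal the ordinary derivative.

A *contraction* is a product of factors $\partial^\alpha\psi$ with indices contracted in pairs. It is *mixed* if some left field index is contracted with a right field index. Derivative indices are neither left nor right. Free left or right indices are treated as indices of one more field.

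Let $P$ be the group generated by linear coordinate changes, constant shifts of $B$ and $d$ and, in the frame version, constant rotations by $K$. It acts transitively on constant backgrounds, with stabilizer $O(V)$.

A local expression is *natural* if it is $P$-covariant and its value at a point where $\psi=0$ is a combination of contractions with coefficients polynomial in $D$. This is our meaning of background independence. In that value every factor is differentiated, and every such combination has a unique natural extension.

An expression is *manifest* if it is a polynomial in $\mathcal H$ (or $E$), its derivatives and the derivatives of $d$, contracted as follows. Doubled indices are contracted with the $O(D,D)$ metric, and frame indices with the metrics of $V$ and $\bar V$. An action is natural or manifest if it equals $\int e^{-2d}L$ with $L$ of that kind.

### Actions

An *admissible action* is a formal series
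$$S=S_0+\sum_{m\ge1}\alpha'^mS_m,\qquad S_0=\int e^{-2d}\Big(R+4(\partial\phi)^2-\tfrac1{12}H^2\Big),$$
with the following properties.

* Its Lagrangian is $e^{-2d}$ times metric contractions of the curvature, $H$, $\partial\phi$ and their covariant derivatives. The coefficients are independent of $D$, or polynomial in $D$.
* The heterotic replacement $H\to H+a\alpha'\,\Omega_{\rm CS}(e^+)$ is allowed. After expansion, $S_m$ has $2m+2$ derivatives.
* For $m\geq1$ the functional $S_m$ is at least cubic in $\psi$. This is the usual scheme with uncorrected propagator, which covariant redefinitions always achieve.

**Theorem.** *For an admissible action $S$, the following conditions, each required for all $D$, are equivalent.*

1. *The tree amplitudes of transverse states $e_i=\varepsilon_i\otimes\bar\varepsilon_i$ can be written without any product $\varepsilon_i\cdot\bar\varepsilon_j$.*
2. *On fields independent of one coordinate $y$, $S$ is invariant under a formal local transformation whose linear part is the Buscher reflection of the right-moving $y$-index.*
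3. *A local redefinition $\psi\mapsto\psi+O(\alpha'\psi^2)$ makes $S$ manifest in the frame version, to all orders in $\alpha'$.*

*When these hold, the gauge transformations can also be chosen manifest. They reduce to the usual ones at $\alpha'=0$. The redefinition is natural, apart from one Wess–Zumino shift of $B$ at order $\alpha'$.*

*If $a=0$ and $S_1=0$, the same holds in the metric version, with an entirely natural redefinition.*

To apply the theorem to string theory we take two standard facts as input. First, the tree-level effective action is a dimension-independent covariant action that reproduces the sphere amplitudes. These amplitudes make sense in any $D$ after adding a spectator conformal field theory. Second, they are integrals of a correlator in the $\varepsilon_i$ times a correlator in the $\bar\varepsilon_i$ [14]. This is condition 1.

**Corollary.** *The tree-level NS–NS actions of the bosonic, heterotic (without gauge fields) and type II strings are manifestly $O(D,D)$-invariant double field theories to all orders in $\alpha'$. The type II action, including $\zeta(3)\alpha'^3R^4$, can be written with $\mathcal H$ and $d$ alone.*

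In particular, one choice of uncompactified fields makes the $O(d,d)$ transformations of every toroidal reduction free of $\alpha'$ corrections.

The proof removes mixed contractions by induction on the number of fields. Section 4 replaces a duality-invariant vertex by an unmixed one. Sections 5 and 6 show that this can be done without losing background independence.

## 3. Preliminaries

By Weyl's fundamental theorems [15], contractions span the orthogonal invariants. At fixed degree and large $D$, they satisfy no relations beyond the symmetries of their factors. So an identity between contractions, proved in one large dimension, holds in every dimension. Below, $D$ is always large compared with the order considered. We complexify freely and take real parts at the end.

**Lemma 1.** *A natural expression is manifest if and only if its value at $\psi=0$ is unmixed. Every term in the $\psi$-expansion of a manifest expression is unmixed.*

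*Proof.* The expansion of a manifest expression is $K$-covariant when derivatives are regarded as doubled. Hence it is unmixed.

Conversely, take an unmixed contraction of $N$ differentiated factors. Regard each derivative index as left or right to match its partner. Replace $\partial^\alpha\theta$ by the corresponding projection of $E^{-1}\partial^\alpha E$, or of $\partial^\alpha\mathcal H$. The result is manifest. Up to normalization, its value is the given contraction plus unmixed contractions with more factors. The number of factors cannot exceed the number of derivatives, so downward induction finishes the proof. ∎

### The free theory

Let $k\in V$ and $\bar k\in\bar V$ satisfy $k^2=\bar k^2=q$. For ordinary plane waves $e^{k\cdot x}$ we have $\bar k=k$. Put $u=e\bar k+2dk$ and $\bar u=ke+2d\bar k$. The linearized field operator and gauge transformations of $S_0$ are [3]
$$\mathcal K(e,d)=\big(qe-u\otimes\bar k-k\otimes\bar u,\ -4(ke\bar k+4qd)\big),$$
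$$\mathcal R(\lambda,\bar\lambda)=\big(\lambda\otimes\bar k+k\otimes\bar\lambda,\ -\tfrac14(k\cdot\lambda+\bar k\cdot\bar\lambda)\big).$$
The operator $\mathcal K$ is symmetric and $\mathcal K\mathcal R=0$. With $G_0=\mathrm{diag}(1,-\frac18)$, substitution gives
$$G_0\mathcal K(e,d)=q\,(e,d)-\mathcal R(u,\bar u).\tag{1}$$
The Lorentz components of $\theta$ do not enter $\mathcal K$ and are pure gauge.

Suppose $k,\bar k\ne0$. Then $\ker\mathcal R$ is spanned by $(k,-\bar k)$. If $q\neq0$, (1) shows that every solution is pure gauge.

If $q=0$, a solution has $(u,\bar u)=t(k,-\bar k)$. A gauge transformation shifts $t$ by $\frac12(\bar k\cdot\bar\lambda-k\cdot\lambda)$, so $t$ and $d$ can both be set to zero. The solutions modulo gauge are therefore
$$W=(k^\perp/k)\otimes(\bar k^\perp/\bar k).$$

### Amplitudes

We use the perturbiner definition [16]. Let $S-S_0$ be at least cubic, and suppose $S$ has a gauge symmetry whose field-independent part is that of $S_0$.

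Let $N\ge3$ and $k_I=\sum_{i\in I}k_i$. Momenta with $\sum k_i=0$ are *generic* if $k_1,\dots,k_{N-1}$ are independent and $k_I^2\ne0$ for $2\le|I|\le N-2$. Take generic momenta and any $\psi_i\in\ker\mathcal K(k_i)$. We do not require $k_i^2=0$.

With commuting variables $t_i$ satisfying $t_i^2=0$, put
$$\psi=\sum_{I\neq\emptyset} t_I\psi_Ie^{k_I\cdot x},\qquad t_I=\prod_{i\in I}t_i .$$
Impose the field equations on the coefficients with $|I|\le N-2$. The *amplitude* is the coefficient of $t_1\cdots t_N$ in the Lagrangian.

**Lemma 2.** *The amplitude is well defined. It is the sum of tree diagrams with propagator $-G_0/k_I^2$. It vanishes if one $\psi_i$ is pure gauge, and it is unchanged by local redefinitions $\psi\mapsto\psi+O(\psi^2)$.*

*Proof.* The equation at $I$ is $\mathcal K\psi_I+J_I=0$, where $J_I$ depends on smaller subsets. By the Noether identity, $J_I$ annihilates the gauge modes. So $J_I$ lies in the image of $\mathcal K$, and by (1), $\psi_I=-G_0J_I/k_I^2$ is a solution.

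Two solutions that first differ at $I$ differ there by a gauge mode. A gauge transformation with parameter $t_I\xi e^{k_I\cdot x}$ removes the difference and preserves the amplitude. The same argument removes a pure gauge $\psi_i$. The $\psi_I$ with $|I|\ge N-1$ multiply equations that already hold, so they do not contribute.

Finally, a redefinition maps solutions to solutions with the same $\psi_i$, and total derivatives do not contribute. ∎

If $O\in O(V)$ fixes all $k_i$, then $\hat O=(1,O)\in K$ preserves each $\ker\mathcal K(k_i)$. Call a function of $(k_i,\psi_i)$ *T-invariant on shell* if it is unchanged by $\psi_i\mapsto\hat O\psi_i$, for all generic momenta, all such $O$ and all $\psi_i\in\ker\mathcal K(k_i)$. Tree diagrams built from unmixed vertices are unmixed, hence T-invariant. For $S_0$ this is the factorization discussed in [17].

**The easy implications.** Lemmas 1 and 2 give $3\Rightarrow1$. Conjugating the linear reflection by the redefinition gives $3\Rightarrow2$.

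Condition 1 implies T-invariance of the amplitudes, because gauge modes decouple. Condition 2 gives invariance under every reflection that fixes the momenta. These reflections generate the pointwise stabilizer of $\Pi=\mathrm{span}(k_i)$. Indeed, they generate a normal subgroup containing the Levi factor $O(\Pi^\perp/\Pi\cap\Pi^\perp)$, whose normal closure is the whole stabilizer.

It remains to derive condition 3 and the supplements from T-invariance of the amplitudes.

## 4. Vertices modulo the field equations

For one leg, let $F$ be the Koszul–Tate complex [18] of the free theory. It is a complex of free modules over functions of $(k,\bar k)$, with these generators:

| generators | degree | weight | differential $\delta$ |
|---|---|---|---|
| $\psi$ | 0 | 0 | $0$ |
| $\psi^*=(e^*,d^*)$ | 1 | 2 | $\mathcal K\psi$ |
| $(\lambda^*,\bar\lambda^*)$ | 2 | 3 | $\mathcal R^T\psi^*$ |
| $\chi^*$ | 3 | 4 | $k\cdot\lambda^*-\bar k\cdot\bar\lambda^*$ |

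Momenta have weight one, so $\delta$ preserves weight. For $j\geq2$ legs, let
$$Z^\sharp=\Big\{(k_i,\bar k_i)_{i\le j}:\ \sum k_i=\sum\bar k_i=0,\quad k_i\cdot k_l=\bar k_i\cdot\bar k_l\Big\},$$
and let $Z^\flat\subset Z^\sharp$ be the diagonal $\bar k_i=k_i$. For a tensor representation $Y$ of $K$, put
$$C^\sharp=\big(\Gamma(Z^\sharp,F^{\otimes j})\otimes Y\big)^K,\qquad C^\flat=\big(\Gamma(Z^\flat,F^{\otimes j})\otimes Y\big)^{O(V)}.$$
For trivial $Y$, $C^\flat_0$ is the space of $j$-point vertices.

**Proposition 3.** *Restriction identifies $C^\sharp$ with the unmixed part of $C^\flat$. Moreover:*

(a) *$H_p(C^\sharp)=H_p(C^\flat)=0$ for $p\ge2$, and also for $p=1$ if $j\ge3$.*

(b) *$H_p(C^\sharp)\to H_p(C^\flat)$ is injective, except possibly for $j=2$, $p=0$.*

(c) *For $j\ge3$, a vertex that is T-invariant on shell lies in $C_0^\sharp+\delta C_1^\flat$. If it is T-invariant for all $\psi_i\in\Psi$, it lies in $C_0^\sharp$.*

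(d) *Let $j=2$ and $Y=\Psi^*$, and fix an even weight $n\ge4$. Then $H_0(C^\sharp)\to H_0(C^\flat)$ is injective, and the part of $H_1(C^\flat)$ invariant under exchange of the legs vanishes.*

(e) *If momentum conservation is omitted, then $H_1(C^\flat/C^\sharp)=0$ for all $j\ge1$.*

*Proof.* **Step 1: geometry.** Let $Z$ be either variety. Let $U\subset Z$ be the open set where $k_1,\dots,k_{j-1}$ are independent, and so are $\bar k_1,\dots,\bar k_{j-1}$. The Gram map is a submersion on independent tuples. Hence $U$ is smooth, and the $k_i\cdot k_l$ with $i\le l<j$ are part of a local coordinate system.

Dependent tuples have codimension $D-j+2$. After eliminating the last leg, $Z^\sharp$ is cut out by only $\binom j2$ equations. For large $D$, therefore, $Z$ is a reduced complete intersection, and the codimension $\kappa$ of $Z\setminus U$ is as large as we wish.

By Witt's theorem, each fibre of the Gram map on independent tuples is a single orthogonal orbit. Consequently
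$$\pi:U^\flat\times O(V)\to U^\sharp,\qquad (k,O)\mapsto(k,Ok)$$
is smooth and surjective. So restriction to the diagonal is injective on invariants. By Weyl's theorem its image is the unmixed part.

Since $Z$ is affine and Cohen–Macaulay, $\Gamma(U,\mathcal O)=\Gamma(Z,\mathcal O)$ and $H^i(U,\mathcal O)=0$ for $0<i<\kappa-1$. The complex $F^{\otimes j}$ has length $3j$. Taking $\kappa>3j+2$, we obtain
$$H_p\,\Gamma(Z,F^{\otimes j})=\mathbb H^{-p}(U,F^{\otimes j})\qquad(p\ge0).\tag{2}$$

**Step 2: local form.** On $U$ all momenta are nonzero, so $\mathcal R$ has constant rank. Locally, $F$ is the sum of a split exact complex, a free module in degree zero, and a square matrix $A$ from degree one to degree zero. Here $A$ is $\mathcal K$ modulo gauge modes. By (1) there is a matrix $A'$ with $A'A=q$.

If $q\ne0$, then $A$ is invertible. At a point $z$ with $q(z)=0$, split off an invertible block so that $A(z)=0$. Differentiating $A'A=q$ at $z$ shows that $A'(z)$ is invertible. So the remaining block is equivalent to $q$ times the identity.

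Thus, up to split exact summands, $F$ is locally a sum of copies of $\mathcal O$ and of $[\mathcal O\xrightarrow{q}\mathcal O]$. This description restricts to the diagonal.

Let $\mathscr H_p$ be the homology sheaves of $F^{\otimes j}$ on $U$. The fibre of $\mathscr H_0$ at a point is the space of multilinear forms on $\prod_i\ker\mathcal K(k_i,\bar k_i)$.

If $j\ge3$, the functions $q_1,\dots,q_j$ are part of a coordinate system. Then $\mathscr H_p=0$ for $p>0$, and $\mathscr H_0$ is locally a sum of sheaves $\mathcal O/(q_i:i\in I)$. These are reduced, so a section of $\mathscr H_0$ is determined by its values in the fibres. By (2), the homology is $\Gamma(U,\mathscr H_0)$, in degree zero.

If $j=2$, then $q_1=q_2=q$. Only $\mathscr H_0$ and $\mathscr H_1$ occur, and $\mathscr H_1$ is a vector bundle on $\{q=0\}$. Equation (2) gives $H_p=0$ for $p\ge2$, $H_1=\Gamma(U,\mathscr H_1)$, and an exact sequence
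$$0\to H^1(U,\mathscr H_1)\to H_0\to\Gamma(U,\mathscr H_0).\tag{3}$$

This proves (a). A $K$-invariant section of $\mathscr H_p\otimes Y$ that vanishes on the diagonal vanishes in every fibre, and so is zero. This proves (b).

Without momentum conservation, take all $j$ momenta independent in the definition of $U$. Then the $q_i$ are independent coordinates for every $j\ge1$. The argument for $j\ge3$ applies and gives (e).

**Step 3: proof of (c).** A vertex $L$ defines a section of $\pi^*\mathscr H_0$, whose value at $(k,O)$ is $L(k;\hat O^{-1}\psi_i)$. T-invariance says that these values agree at any two points over the same generic point of $U^\sharp$.

Generic points are dense in each subvariety $\{q_i=0,\ i\in I\}$. This is because $k_J^2$ is not a linear combination of the $q_i$ when $2\le|J|\le j-2$. Since $\pi$ is smooth, the local form in Step 2 shows that the two pullbacks of the section to the fibre product of $\pi$ agree.

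By faithfully flat descent, we get a $K$-invariant section of $\mathscr H_0$ on $U^\sharp$. By (2) and averaging over $K$, it is represented by some $L^\sharp\in C_0^\sharp$. By (2) on the diagonal, $L-L^\sharp\in\delta C_1^\flat$.

For the second statement, apply the same argument with $F$ replaced by its degree-zero term.

**Step 4: proof of (d).** The torsion subsheaf of the one-leg homology is the bundle $W^*$ on $\{q=0\}$. Hence
$$\mathscr H_1=W^*\otimes W^*\otimes\mathrm{Tor}_1(\mathcal O/q,\mathcal O/q).$$
The last factor is generated by $x_1-x_2$, where $\delta x_i=q$. It has weight two and is odd under exchange of the legs.

Consider a boost that rescales the null vectors $k,\bar k$ with weight one and acts trivially on $W$. Its weights on $\Psi^*$ are at most two, and weight two occurs only on $k\otimes\bar k$.

A class of weight $n$ in $H_1(C^\flat)$ is an equivariant $\Psi^*$-valued bilinear form $b_k$ on $W$, homogeneous of degree $n-2$ in $k$. It must have boost weight $n-2$, so it vanishes for $n>4$.

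For $n=4$ it is $k\otimes k$ times an $O(D-2)$-invariant form on $W=(\mathbb C^{D-2})^{\otimes2}$. All three such forms are symmetric. But exchange invariance requires $b_k(w,w')=-b_{-k}(w',w)$. So $b=0$.

For injectivity, by (3) it suffices to show that $H^1(U^\sharp,\mathscr H_1\otimes\Psi^*)^K$ vanishes in weight $n$. The support of $\mathscr H_1$ is one $K$-orbit. Its stabilizer has unipotent radical with Lie algebra
$$\mathfrak n=(k\wedge k^\perp)\oplus(\bar k\wedge\bar k^\perp),$$
which has boost weight one. By Shapiro's lemma, the group in question is a subquotient of the part of $\mathfrak n^*\otimes W^*\otimes W^*\otimes\Psi^*$ of boost weight $n-2$. All boost weights there are at most one, while $n-2\geq 2$. ∎

## 5. Keeping background independence

Proposition 3(c) may produce total derivatives and redefinitions that contain undifferentiated fields. Such terms have no natural extension. We now remove them by descent equations, in the manner of [18].

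Call a polynomial *differentiated* if every factor $\psi$ carries a derivative.

**Proposition 4.** *Let $n\ge4$ be even and $3\le N\le n$. Let $L$ be a differentiated scalar with $N$ factors and $n$ derivatives, whose vertex is T-invariant on shell. Then*
$$L=L^\sharp+\partial_aJ^a+X\cdot\mathcal K\psi+L^{\rm exc},$$
*where $L^\sharp$ is unmixed and $L^\sharp,J,X$ are differentiated. If $N<n$, then $L^{\rm exc}=0$. If $N=n$, then*
$$L^{\rm exc}=w^{a_1\dots a_n}(\partial_{a_1}\psi,\dots,\partial_{a_n}\psi)+H^{abc}\,w'(\partial_a\psi,\partial_b\psi,\partial_c\psi).\tag{4}$$
*Here $w$ and $w'$ are constant alternating forms, $H$ is linearized, and the second term occurs only for $n=4$.*

*Proof.* Consider differential forms on spacetime whose coefficients are polynomials in the generators of $F$, their derivatives, and a constant odd ghost $c\in\Psi$. Identify $(D-p)$-forms with $p$-vectors and give them additional degree $p$ and weight $p$. Their indices are neither left nor right.

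Let $\Delta=\delta+\mathrm d_x$, where $\mathrm d_x$ is the spacetime exterior derivative. Let $\gamma$ be the odd derivation that sends the undifferentiated $\psi$ to $c$ and kills all other generators. Then $\Delta$ and $\gamma$ are anticommuting differentials.

Let $\mathcal C^\flat$ be the Lorentz-invariant part of weight $n$ with $N$ factors, counting ghosts. Let $\mathcal C^\sharp$ be its unmixed subcomplex, and put $Q=\mathcal C^\flat/\mathcal C^\sharp$.

The homotopy $c\mapsto\psi$ preserves $\mathcal C^\sharp$. It shows that $\gamma$ is exact on $Q$ in positive ghost number. In ghost number zero, the kernel of $\gamma$ is the differentiated part.

We claim that *the $\Delta$-homology of $Q$ in degree $r$ with $r$ ghosts vanishes for $1\le r\le N$*, with two exceptions. Let $j=N-r$ be the number of other factors.

For $j\ge1$, $\mathrm d_x$ is the Koszul differential of the total momentum. It is exact except on top forms, where its cokernel imposes momentum conservation. It also preserves the splitting into mixed and unmixed terms. So the $\Delta$-homology of $Q$ is the permutation-invariant homology of $C^\flat/C^\sharp$, with $Y=\Lambda^r\Psi^*$. There are three cases.

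* **$j\ge2$.** The claim follows from the exact sequence
$$H_r(C^\flat)\to H_r(C^\flat/C^\sharp)\to H_{r-1}(C^\sharp)\to H_{r-1}(C^\flat)$$
and Proposition 3(a), (b), (d).

* **$j=1$.** The momentum is zero. A class is an undifferentiated generator of degree $r=N-1\ge2$, times ghosts. Its weight is $N\le4$, so $N=n=4$, and the class is $\chi^*w'(c,c,c)$. Up to nonzero constants, $\partial\cdot H$ is $\delta$ of the antisymmetric part of $e^*$. The divergence of that part is $\delta(\lambda^*-\bar\lambda^*)$, and $\partial\cdot(\lambda^*-\bar\lambda^*)=\delta\chi^*$. So $\chi^*$ is represented by a $\Delta$-cycle $z=*H+(\text{antifields})$.

* **$j=0$.** A class is $z\,w(c,\dots,c)$, with $z$ a constant form of degree and weight $N$. So $N=n$.

The last two cases are the exceptions.

By Proposition 3(c), $L=\Delta u_1$ in $Q$. Since $\gamma L=0$, the element $\gamma u_1$ is a $\Delta$-cycle. Using the claim, solve successively
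$$\gamma u_r=-\Delta u_{r+1},$$
where $u_r$ has degree $r$ and $r-1$ ghosts.

The Lagrangian $z\wedge w(\mathrm d_x\psi,\dots,\mathrm d_x\psi)$ has the descent
$$u_i=\pm z\wedge w(c,\dots,c,\psi,\mathrm d_x\psi,\dots,\mathrm d_x\psi),$$
which ends in $\pm z\,w(c,\dots,c)$. So whenever we meet an exceptional class, we can cancel it by subtracting a term of (4) from $L$. The descent then reaches $\gamma u_N=0$.

Now go back up. If $\gamma u_r=0$ and $r\ge2$, write $u_r=\gamma v$ and replace $u_{r-1}$ by $u_{r-1}-\Delta v$. The new element is $\gamma$-closed and has the same image under $\Delta$. Eventually $\gamma u_1=0$, so $u_1$ is differentiated.

The two components of $u_1$ are a current and a term linear in $\psi^*$. Moving derivatives off $\psi^*$ gives the stated formula. ∎

The operators $\delta$, $\mathrm d_x$ and $\gamma$ never create a trace $\delta^a_a$. Thus the formula in Proposition 4 is an identity of contractions, valid in every dimension.

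## 6. The exceptional terms

Let $\mathrm d_F$ be the exterior derivative on field space, and let an underline denote pullback to spacetime. Including the measure, the natural extension of (4) is
$$\underline\omega+e^{-2d}H\cdot\underline\rho.\tag{5}$$
Here $\omega$ is a $\Lambda^nV$-valued $n$-form proportional to $e^{-2d}$, whose values are contracted with the derivative indices. The three-form $\rho$ is $P$-invariant and occurs only for $n=4$.

**Proposition 5.** *Let $n=2m+2$, and use the frame version if $m=1$. Suppose $S$ has T-invariant amplitudes and is manifest through order $\alpha'^m$, apart from $\alpha'^m$ times (5). Then (5) is the sum of a manifest term, a divergence and, if $m=1$, a term $e^{-2d}H\cdot\underline\varpi$ with $\varpi$ closed and $P$-invariant.*

*Proof.* **Step 1: the case $\rho=0$.** Let $\beta$ be the value of $\mathrm d_F\omega$ at $\psi=0$. Exact forms pull back to divergences. By the radial homotopy formula, $\underline\omega$ therefore starts, modulo a divergence, with an $(n+1)$-point vertex. This vertex is a nonzero multiple of
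$$\beta(\psi_1,\dots,\psi_{n+1})\cdot(k_1\wedge\dots\wedge k_n).\tag{6}$$
All other diagrams at this order are unmixed. So (6) is T-invariant on shell.

Fix a nondegenerate $n$-plane $\Pi$, and $O$ fixing $\Pi$ pointwise. Any $n+1$ general null vectors of $\Pi$ can be rescaled to generic momenta, and rescaling does not change $\ker\mathcal K$. Up to a scalar, the wedge in (6) depends only on $\Pi$. By continuity and multilinearity, (6) is $\hat O$-invariant for all $\psi_i$ in the span of the spaces $\ker\mathcal K(k)$, with $0\ne k\in\Pi$ null.

This span is all of $\Psi$. Indeed, $\Pi\cap\varepsilon^\perp\cap\bar\varepsilon^\perp$ has dimension at least two, so it contains a nonzero null vector. This gives $\varepsilon\otimes\bar\varepsilon$, and gauge modes give the other directions. By the second part of Proposition 3(c), $\beta$ is unmixed.

Let $\iota$ be contraction with $\partial/\partial d$. Since $\omega$ is proportional to $e^{-2d}$, Cartan's formula gives
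$$-2\omega=\iota\,\mathrm d_F\omega+\mathrm d_F\,\iota\omega .$$
The first term pulls back to a manifest Lagrangian by Lemma 1. The second pulls back to a divergence.

**Step 2: $\mathrm d_F\rho$ is unmixed.** Now let $n=4$, and let $\tau$ be the value of $\mathrm d_F\rho$ at zero. In the radial homotopy formula for $\rho$, the exact part can be removed at order $\alpha'$ by a formal redefinition of $B$. This does not change amplitudes.

So the five-point contribution of (5) is a multiple of (6), plus a nonzero multiple of
$$H_5(k_1,k_2,k_3)\,\tau(\psi_1,\dots,\psi_4)\tag{7}$$
and of its analogues with another leg in place of leg 5. The total is T-invariant on shell.

Choose generic null momenta spanning a nondegenerate four-plane $\Pi$. Choose $\psi_5$ transverse, with polarizations in $\Pi$ and $H_5(k_1,k_2,k_3)\ne0$. Choose $\psi_1,\psi_2,\psi_3$ with $d=0$ and all indices in $\Pi^\perp$. For $\psi_4$ take either a state of the same kind, or $\mathcal R(\lambda,\lambda)$ with $\lambda\in\Pi$ and $k_4\cdot\lambda\ne0$.

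In both cases the analogues of (7) vanish. So does (6): its four antisymmetric indices would have to contract with $\psi_4$ and $\psi_5$, and $\psi_4$ is either orthogonal to $\Pi$ or symmetric. Hence (7) alone is invariant under $O\in O(\Pi^\perp)$.

By Weyl's theorems in $\Pi^\perp$, the first choice shows that the part of $\tau$ not involving $d$ is unmixed. That part then vanishes on the second choice, which shows that $\iota\tau$ is unmixed too.

Thus $\tau$ is $K$-invariant, and (7) is always T-invariant. It follows that (6) is T-invariant on shell, so Step 1 applies to $\omega$.

**Step 3: a primitive.** The form $\mathrm d_F\rho$ equals the left-invariant form on $G\times\mathbb R$ with value $\tau$, since both are $P$-invariant. So $\tau$ is a Lie algebra cocycle.

Because $\mathfrak g$ is simple, $H^4(\mathfrak g\oplus\mathbb R)$ is spanned by the Cartan three-form times $\mathrm d_Fd$. This class restricts nontrivially to $\mathfrak k\oplus\mathbb R$. But on $E_0K\times\mathbb R$, our form has the invariant primitive $\rho$. Hence the class of $\tau$ is zero.

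By averaging, choose a left-invariant and $K$-invariant primitive $\rho'$. The equation $\mathrm d_F\rho'=\mathrm d_F\rho$ is an identity of contractions, so $\rho'$ can be chosen uniformly in $D$.

In $H\cdot\underline{\rho'}$, all indices of $H$ contract with derivatives. So this term is unmixed, and hence manifest. Put $\varpi=\rho-\rho'$. ∎

## 7. Proof of the theorem

### The action

Suppose $S$ is natural and is manifest below order $\alpha'^m$. Let $L$ be its Lagrangian at that order, and put $n=2m+2$.

We may assume that $L$ starts with three factors. A one-factor term is the divergence of a differentiated current. After removing its natural extension, the two-factor term is a divergence, since $S_m$ is at least cubic. Its current can also be chosen differentiated. Indeed, for $n\ge3$, any two distributions of the derivatives are connected by moving one derivative at a time without leaving a factor bare.

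Suppose now that $L$ is manifest up to terms with at least $N\geq 3$ factors, and let $L_N$ be the leading remainder. The $N$-point amplitude at order $\alpha'^m$ is the vertex of $L_N$ plus unmixed diagrams. So $L_N$ is T-invariant on shell.

Write $L_N=\sum D^iL_{N,i}$. Solutions and rotations in one dimension extend trivially to all higher dimensions. Varying the ambient dimension shows that each $L_{N,i}$ is T-invariant. Apply Proposition 4 to each of them.

Extend $L^\sharp$, $J$ and $X$ naturally, and proceed as follows.

* The extension of $L^\sharp$ is manifest, by Lemma 1.
* Subtract the divergence $\partial_a(e^{-2d}J^a)$, whose leading term is $\partial_aJ^a$.
* Redefine $(E,d)\mapsto(E\exp(-\alpha'^mX_\theta),\,d-\alpha'^mX_d)$. At order $\alpha'^m$, this adds a natural term with leading part $-X\cdot\mathcal K\psi$.

Since $X$ is at least quadratic, the amplitudes and the hypotheses of Lemma 2 are preserved. If $N<n$, the remainder now has at least $N+1$ factors. There are no terms with more than $n$ factors. So after finitely many steps only (5) remains, and Proposition 5 applies.

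For $m\ge2$ this completes the step. For $m=1$ the term $e^{-2d}H\cdot\underline\varpi$ remains. Write $\varpi=\mathrm d_F\sigma$ near $\psi=0$, and begin the construction by shifting $B\mapsto B+s\alpha'\underline\sigma$ in the original action.

The original action depends on $B$ only through $H$. The shift is therefore the natural substitution $H\mapsto H+s\alpha'\underline\varpi$, even though $\sigma$ need not be natural. For a suitable constant $s$, it cancels the remaining term.

Each order in $\alpha'$ is changed only finitely often, so the redefinitions converge formally. This proves condition 3. Frames were needed only for $m=1$. If $a=0$ and $S_1=0$, that step is absent and the proof runs in the metric version.

### The gauge transformations

Natural redefinitions carry natural gauge transformations to natural ones. The Wess–Zumino shift needs a separate check. Under a variation $v$ of the fields, $\underline\varpi$ changes by $\mathrm d_x\underline{\iota_v\varpi}$. So the shifted action is invariant if we add
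$$s\alpha'\big(\iota_\xi\underline\varpi-\underline{\iota_v\varpi}\big)$$
to the variation of $B$, where $\xi$ is the diffeomorphism parameter. This prescription determines a natural $v$ recursively in $\alpha'$.

The manifest action thus has natural gauge transformations. Suppose they are manifest up to a leading remainder $\alpha'^mv_N$, which is linear in the parameter and has $N$ differentiated factors. The Lorentz components of $v_N$ can be absorbed in the Lorentz parameter.

Invariance of the action shows that $\int\mathcal K\psi\cdot v_N$ is unmixed. Move all derivatives off the parameter. Then $\psi^*\cdot v_N$ is a cycle in the quotient complex of Proposition 3(e), so it is a boundary. The differential preserves the number of undifferentiated $\psi$'s, so the primitive can be chosen differentiated.

The primitive has a part quadratic in $\psi^*$ and a part linear in $(\lambda^*,\bar\lambda^*)$. Taking the Euler derivative with respect to $\psi^*$ gives
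$$v_N=v^\sharp+\mu\,\mathcal K\psi+\mathcal R\zeta,$$
where $v^\sharp$ is unmixed and $\mu$ is a skew-adjoint differential operator.

Extend $\mu$ to a natural skew-adjoint operator and apply it to the full field equations. This is a trivial symmetry. Extend $\zeta$ naturally and use it as a field-dependent gauge parameter. Subtracting $\alpha'^m$ times these two symmetries leaves a manifest term and a remainder with more factors.

Induction on $N$ and $m$ gives manifest gauge transformations. They differ from the transported ones only by trivial symmetries and an invertible change of parameters. ∎

## 8. Relation to the no-go results

**Order $\alpha'$.** Only Step 3 of Proposition 5 fails in the metric version. On $G/K$, the first Pontryagin form of $V$ has no invariant primitive. This exception occurs only at four derivatives, which is where Hohm [7] found that frames are necessary.

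**Hronek–Wulff.** The analysis in [10] leaves generalized diffeomorphisms undeformed and builds the action from generalized fluxes. Our redefinitions need not be diffeomorphism covariant, so they may deform generalized diffeomorphisms. There is no conflict with that computation, and we do not claim a flux formulation.

**Hsia–Kamal–Wulff.** The Corollary does contradict the conclusion of [11]. I have not redone their computation, but one possible source of the discrepancy is the following. Their argument requires certain terms containing $\Box A$, with $A$ a Kaluza–Klein vector, to be absent from the duality-violating part of the reduced action. Their list of such terms, equation (12) there, is given only modulo terms quadratic in the field equations. The nonlinear expansion of those omitted terms can contain $\Box A$.

**Scope.** The theorem concerns formal series in $\alpha'$ for the classical, strongly constrained NS–NS theory. It reduces each order to a finite linear problem and proves that this problem has a solution. It does not give a closed formula for the result.

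## References

1. I. Vaisman, *Towards a double field theory on para-Hermitian manifolds*, arXiv, September 2012.
2. W. Siegel, *Superspace duality in low-energy superstrings*, hep-th/9305073.
3. C. Hull, B. Zwiebach, *Double field theory*, arXiv:0904.4664.
4. O. Hohm, C. Hull, B. Zwiebach, *Generalized metric formulation of double field theory*, arXiv:1006.4823.
5. O. Hohm, B. Zwiebach, *On the Riemann tensor in double field theory*, arXiv:1112.5296.
6. D. Marqués, C. Núñez, *T-duality and α′-corrections*, arXiv:1507.00652.
7. O. Hohm, *Background independent double field theory at order α′: metric vs. frame-like geometry*, arXiv:1612.06453.
8. W. Baron, D. Marqués, arXiv:2009.07291; S. Hronek, L. Wulff, S. Zacarías, *The α′² correction from double field theory*, arXiv:2206.10640.
9. A. Gitsis, F. Hassler, L. Scala, *α′-Bootstrap*, arXiv:2607.05487.
10. S. Hronek, L. Wulff, *O(D,D) and the string α′ expansion: an obstruction*, arXiv:2012.13410.
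11. S. W. Hsia, A. R. Kamal, L. Wulff, *No manifest T-duality at order α′³*, arXiv:2411.15302.
12. A. Arvanitakis, O. Hohm, C. Hull, V. Lekeu, *Homotopy transfer and effective field theory II*, arXiv:2106.08343.
13. A. Sen, Phys. Lett. B 271 (1991) 295.
14. H. Kawai, D. Lewellen, S.-H. H. Tye, Nucl. Phys. B 269 (1986) 1.
15. H. Weyl, *The Classical Groups*, Princeton, 1939.
16. A. Rosly, K. Selivanov, *On amplitudes in self-dual sector of Yang–Mills theory*, hep-th/9611101.
17. O. Hohm, *On factorizations in perturbative quantum gravity*, arXiv:1103.0032.
18. G. Barnich, F. Brandt, M. Henneaux, *Local BRST cohomology in gauge theories*, hep-th/0002245.
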